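\documentclass[10pt,reqno]{amsart}
\usepackage{a4wide}
\usepackage{amssymb}
\allowdisplaybreaks[1]
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Lp}{\mathrm{L}}
\newcommand{\Cs}{\mathrm{C}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sI}{\mathsf{I}}
\newcommand{\sS}{\mathsf{s}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bE}{\mathbf{E}}

\begin{document}
\title[]{The free group factor is a quantum homogeneous space of a simple Lie group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
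We prove that the free group factor $\Lp(\mathbb{F}_\infty)$ is a compact quantum homogeneous space, in the sense of P.~Kasprzak, of every connected non-compact simple Lie group with finite centre and sufficiently large dimension. Thus the theorem of H\o egh-Krohn, Landstad and St\o rmer, by which the quantum homogeneous spaces of a compact group are injective, does not extend to locally compact groups. The actions are the free Bogoliubov actions of tempered representations. We show that averaging them against a compactly supported continuous function maps $\Lp^1$ into $\Lp^\infty$. As a consequence we obtain separable, simple, non-nuclear $\Cs^*$-dynamical systems with only one covariant representation up to quasi-equivalence. The proof rests on a new entropy inequality for random words.
\end{abstract}
\maketitle

\section{Introduction}
An ergodic action of a non-compact group need not be transitive, and it is not obvious how to express the difference for a space without points. Starting from the quotient construction of S.~Vaes \cite{Vaes}, P.~Kasprzak \cite{Kas} proposed a definition of a quantum homogeneous space (QHS) of a locally compact quantum group. He proved that a QHS of a classical group $G$ with a commutative von Neumann algebra is of the form $G/H$. He also proved that every ergodic action of a compact quantum group is a QHS, and that Rieffel deformations of homogeneous spaces are QHS.

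This leaves open how far a QHS of a classical group can be from a classical space. For compact groups the basic answer is the theorem of H\o egh-Krohn, Landstad and St\o rmer \cite{HLS}: a von Neumann algebra with an ergodic action of a compact group is finite and injective. The corresponding nuclearity statement holds for all co-amenable compact quantum groups \cite{DLRZ}. For non-compact groups, the examples known to us are injective as well. They include the spaces $G/H$, the algebras $\mathrm{B}(\cH)$ of irreducible projective representations and the non-commutative tori. One may therefore expect that homogeneity under a classical group forces injectivity, as it forces transitivity in the commutative case.

We show that this is false, even for compact QHS with an invariant trace. Let $G$ be a connected non-compact simple Lie group with finite centre and large dimension, such as $\mathrm{SL}_n(\R)$ or $\mathrm{SO}_0(n,1)$ with $n$ large. Let $\alpha$ be the free Bogoliubov action on $\Lp(\mathbb{F}_\infty)$ of any tempered orthogonal representation of $G$. Our main result, Theorem \ref{main}, says that for every $f\in\Cs_c(G)$
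\begin{equation}\label{ultra}
\Bigl\|\int_G f(g)\,\alpha_g(x)\,dg\Bigr\|\leq C_f\,\tau(|x|),\qquad x\in\Lp(\mathbb{F}_\infty),
\end{equation}
with the operator norm on the left. This is the estimate satisfied by $\Lp^\infty(G/\Gamma)$ for a cocompact lattice $\Gamma$, and it makes $\Lp(\mathbb{F}_\infty)$ a compact QHS. The $\Cs^*$-algebra of all norm continuous elements is separable, simple and non-nuclear, and each of its covariant representations generates $\Lp(\mathbb{F}_\infty)$. Moreover every $G$-smooth vector of the full Fock space is a bounded operator.

Free Bogoliubov actions come from Voiculescu's free Gaussian functor \cite{VDN}; for locally compact groups they were studied in \cite{Vaesso}. The closest earlier estimate we know is the ultracontractivity of the free Ornstein--Uhlenbeck semigroup, due to P.~Biane \cite{Bi} and M.~Bo\.zejko \cite{Bo}. That semigroup damps the $k$-th tensor power exponentially in $k$. Averaging over $G$ gives no such decay: for the regular representation, it has the same norm on all tensor powers. We use instead the fact that a smooth tensor cannot be close to a product at many places. Its precise form is the entropy inequality of Theorem \ref{entropy}, which is reminiscent of the Mermin--Wagner principle that continuous symmetries are not broken in one dimension. We prove it by comparing a near-maximizer with competitors built from conditionally independent copies. This strategy is borrowed from the proof of Marton's conjecture by Gowers, Green, Manners and Tao \cite{GGMT}. To return to operators we use the duality between entropy and Brascamp--Lieb type inequalities \cite{CC}, followed by a Moser iteration.

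Some assumption on the dimension is necessary, since \eqref{ultra} fails when $\dim G\leq 6$ (Remark \ref{small}). We do not determine the optimal one. Nor do we know whether every QHS of an amenable group is injective.

The paper is arranged as follows. Section \ref{prem} recalls the definition of a QHS and the properties of entropy that we need. Section \ref{seccpt} characterizes the compact QHS of a locally compact group and describes their covariant representations. The entropy inequality is proved in Section \ref{secent}, and the main theorem in Section \ref{secfree}.

All groups are second countable and all von Neumann algebras on which they act have separable preduals. For a normal tracial state $\tau$ we write $\|x\|_p=\tau(|x|^p)^{1/p}$. Results of \cite{Kas} are numbered as in its arXiv version.

\section{Preliminaries}\label{prem}
Let $\alpha$ be a continuous action of a locally compact group $G$ on a von Neumann algebra $N$. For $f\in\Lp^1(G)$ we put $\alpha_f(x)=\int f(g)\alpha_g(x)\,dg$. The elements $x\in N$ for which $g\mapsto\alpha_g(x)$ is norm continuous form a strongly dense unital $\Cs^*$-subalgebra $N_c$, which contains $\alpha_f(N)$ for every $f$. The coaction $\Delta_N:N\rightarrow\Lp^\infty(G)\bar\otimes N$ is given by $\Delta_N(x)(g)=\alpha_{g^{-1}}(x)$. We write $\cK$ for the compact operators on $\Lp^2(G)$. For a classical group, Definition 3.1 of \cite{Kas} takes the following form.

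\begin{dfn}\label{qhs}
An ergodic action of $G$ on $N$ is a \emph{quantum homogeneous space} if there is an invariant, strongly dense $\Cs^*$-subalgebra $D\subset N_c$ such that
\begin{itemize}
\item $\Delta_N(N)$ is contained in the multiplier algebra $\mathrm{M}(\cK\otimes D)$;
\item if a bounded net $x_i\in N$ converges $*$-strongly to $x$, then $\Delta_N(x_i)y\rightarrow\Delta_N(x)y$ in norm for every $y\in\cK\otimes D$.
\end{itemize}
The algebra $D$ is unique \cite[Proposition 3.4]{Kas}. We call the QHS \emph{compact} if $D$ is unital.
\end{dfn}

We turn to entropy, for which we refer to \cite{CT}. Our random variables take values in countable disjoint unions of Euclidean spaces. These carry the Lebesgue measure, a one-point component having mass one. If $X$ has density $p$, its entropy is $\sH(X)=-\bE\log p(X)$. We write $\sH(X\,|\,Y)$ for conditional entropy and $\sI(X:Y\,|\,Z)\geq0$ for conditional mutual information. The chain rule and the data processing inequality will be used without comment.

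\begin{dfn}
A random variable is \emph{tame} if it takes values in a bounded subset of finitely many components, has a density, and has finite entropy.
\end{dfn}

Entropy on a bounded set is bounded from above. Together with the chain rule, this shows that a tame tuple remains tame after each of the following operations:
\begin{itemize}
\item deleting a member, or making an invertible linear change of variables;
\item adjoining a variable with finitely many values;
\item adjoining a conditionally independent copy of a member given some of the others;
\item conditioning on an event of positive probability, or on almost any value of a member.
\end{itemize}
For this reason all the quantities in Section \ref{secent} are finite.

We need four standard facts. The first is the identity
\begin{equation}\label{inter}
\sI(X:Y\,|\,Q)=\sI(X:Y)+\sI(Q:X,Y)-\sI(Q:X)-\sI(Q:Y).
\end{equation}
Secondly, conditioning on a two-valued variable changes a conditional entropy, or a conditional mutual information, by at most $\log 2$. Thirdly, Jensen's inequality gives, for any function $\xi\geq0$,
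\begin{equation}\label{gibbs}
\bE\log\xi(X)+\tfrac12\sH(X)\leq\log\|\xi\|_2.
\end{equation}
Finally, let $t,t'$ be independent, identically distributed, tame vectors in $\R^d$. The entropy power inequality \cite{CT}, \cite{Lieb}, applied to $t$ and $-t'$, gives
\begin{equation}\label{epi}
\sH(t-t')\geq\sH(t)+\tfrac d2\log 2.
\end{equation}

\section{Compact quantum homogeneous spaces of classical groups}\label{seccpt}
For a classical group, being a compact QHS is a property that can be stated without the auxiliary algebra $D$.

\begin{prp}\label{crit}
Let $\alpha$ be an ergodic action of $G$ on $N$. The following conditions are equivalent:
\begin{itemize}
\item[(i)] $N$ is a compact QHS;
\item[(ii)] for every $f\in\Lp^1(G)$, the map $\alpha_f$ is continuous from the unit ball of $N$ with the $*$-strong topology to $N$ with the norm topology;
\item[(iii)] $N_c$ is norm separable;
\item[(iv)] $\omega\circ\alpha_f$ is normal for all $\omega\in N^*$ and $f\in\Lp^1(G)$.
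\end{itemize}
If they hold, then $D=N_c$.
\end{prp}
\begin{proof}
Let $P_\xi$ be the projection onto a unit vector $\xi\in\Lp^2(G)$, and let $f(g)dg$ be the image of $|\xi(g)|^2dg$ under inversion. Every probability density $f$ arises in this way, and
\[\|\alpha_f(x)\|^2\leq\|\alpha_f(x^*x)\|=\|\Delta_N(x)(P_\xi\otimes1)\|^2.\]
Hence (i) implies (ii). Conversely, (ii) and the last equality give the second condition of Definition \ref{qhs2} for $D=N_c$. The first condition follows, because $\Delta_N(N_c)\subset\mathrm{M}(\cK\otimes N_c)$ and every $x\in N$ is the $*$-strong limit of a bounded net in $N_c$.

The unit ball of $N$ is $*$-strongly separable, and $\bigcup_n\alpha_{f_n}(N)$ is dense in $N_c$ for an approximate unit $(f_n)$ of $\Lp^1(G)$. So (ii) implies (iii).

By Pfitzner's theorem \cite{Pf}, every bounded operator from a von Neumann algebra to a separable Banach space is weakly compact. Under (iii) this applies to $\alpha_f$. Its preadjoint is then weakly compact too, which is equivalent to (iv).

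Under (iv) the set $\{\omega\circ\alpha_f:\|\omega\|\leq1\}$ is weakly compact in $N_*$. By Akemann's theorem \cite{Ak}, bounded $*$-strongly convergent nets converge uniformly on such sets. This gives (ii).
\end{proof}

A $G$-space $X$ consists of one orbit exactly when all covariant representations of $\Cs_0(X)$ are quasi-equivalent as representations of that algebra. Compact QHS have one orbit in this sense.

\begin{prp}\label{cov}
Let $N$ be a compact QHS of $G$. If $(\rho,U)$ is a non-zero unital covariant representation of $(N_c,G)$, then $\rho$ extends to a faithful normal representation of $N$. If $N$ is a $\mathrm{II}_1$ factor, then $N_c$ is simple and has a unique tracial state.
\end{prp}
\begin{proof}
For a vector $v$, a probability density $f$ and $x\in N_c$ we have
\[\|\rho(x)U(f)v\|^2\leq\Bigl\langle\rho\Bigl(\int f(g)\alpha_{g^{-1}}(x^*x)\,dg\Bigr)v,v\Bigr\rangle.\]
By Proposition \ref{crit}(iv), the vector functional of $U(f)v$ is dominated by a normal one, so it is normal. These vectors are total, hence $\rho$ extends normally to $N$. The kernel of the extension is given by an invariant central projection, which vanishes by ergodicity.

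Let $N$ be a $\mathrm{II}_1$ factor and let $\rho$ be any non-zero unital representation of $N_c$. For an open neighbourhood $V$ of the unit, $\int_V^\oplus\rho\circ\alpha_{g^{-1}}\,dg$ is a subrepresentation of a covariant representation. It is therefore normal, and it is faithful because $N$ is a factor. Thus $\|x\|\leq\sup_{g\in V}\|\rho(\alpha_{g^{-1}}(x))\|$ for $x\in N_c$. Shrinking $V$ we see that $\rho$ is faithful, so $N_c$ is simple.

If $\tau'$ is a tracial state of $N_c$, then $\tau'\circ\alpha_f$ is a normal tracial state for every probability density $f$. It equals the trace $\tau$ of $N$. Letting $f$ run through an approximate unit we get $\tau'=\tau$.
\end{proof}

\begin{rem}
Suppose that $G$ has a compact open subgroup $K$ and that $N$ is a compact QHS of $G$. The von Neumann algebra $N^K\subset N_c$ is norm separable, hence finite dimensional. For each of its minimal projections $p$, the group $K$ acts ergodically on $pNp$. So $N$ is injective by \cite{HLS}. The examples of Section \ref{secfree} therefore have no analogue for totally disconnected groups.
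\end{rem}

\section{An entropy inequality for random words}\label{secent}
This section is purely probabilistic. Fix integers $d\geq1$ and $m\geq0$. A \emph{letter} is a point of $\R^d\times\R^m$, and its component in $\R^d$ is its \emph{position}. A \emph{word} is a finite, possibly empty, sequence of letters. We write $|w|$ for the length of $w$ and $AB$ for the concatenation of $A$ and $B$. The pair $(A,B)$ remembers where $A$ ends, while the word $AB$ does not.

For $t\in\R^d$, the word $w+t$ is obtained by adding $t$ to the position of every letter of $w$. If $V$ consists of a word and some integers, then $V+t$ means that the word is translated and the integers are kept. For such a random $V$ and a random vector $t\in\R^d$ we put
\[\sS(t;V)=\sI(t:V)+\sI(t:V+t).\]

\begin{dfn}
A \emph{triple} is a tame random variable $(A,B,t)$, where $A$ and $B$ are words, $B$ is non-empty and $t\in\R^d$. For a triple we write $w=AB$ and $c=|A|$, and we denote by $z$ the position of the first letter of $B$. We call $c$ the \emph{cut}.
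\end{dfn}

Roughly speaking, the next theorem concerns a random word whose law is insensitive to translations on the scale of $z$. If the word can be cut at $K$ places, then its two parts must share an amount of information of order $d\log K$.

\begin{thm}\label{entropy}
There is an absolute constant $C_0\geq4$ with the following property. If $C_0\leq\kappa\leq d/C_0$, then every triple satisfies
\begin{equation}\label{defJ}
\cJ(A,B,t):=\kappa\,\sH(c\,|\,w)-\sI(A:B)-\tfrac14\sS(t;w)+\tfrac18\bigl(\sH(t)-\sH(z)\bigr)\leq405\,\kappa.
\end{equation}
\end{thm}

Fix $\kappa\geq4$ and $n\geq1$. Let $M$ be the supremum of $\cJ$ over all triples with $|w|\leq n$. Only such triples are considered below. The number $\delta=M-\cJ\geq0$ is the \emph{deficit} of a triple. Note that $\cJ$ depends only on the laws of $(w,c)$ and $(w,t)$. We may therefore always arrange that $c$ and $t$ are conditionally independent given $w$.

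\begin{lem}\label{apriori}
The supremum $M$ is finite, and every triple satisfies
\begin{equation}\label{Mh}
M\leq\kappa\,\sH(c\,|\,w)+2\delta.
\end{equation}
If $c$ and $t$ are conditionally independent given $w$, then also
\begin{equation}\label{e0}
\sI(c:t\,|\,w+t)\leq\bigl(2\delta+4\sS(t;w)\bigr)/\kappa.
\end{equation}
\end{lem}
\begin{proof}
We may assume the conditional independence. Put $u=w+t$, $s=\sS(t;w)$, $h=\sH(c\,|\,w)$ and $e=\sI(c:t\,|\,u)$. Then
\[\sH(c\,|\,u)=h+e,\qquad\sI(t:A,B)=\sI(t:w),\qquad\sI(t:u,c)=\sI(t:u)+e.\]
Since $\sH(z+t)\geq\sH(t\,|\,z)$, we have
\begin{equation}\label{tz}
\sH(t)-\sH(z)\leq\sH(z+t)-\sH(z\,|\,t)=\sI(t:z+t)\leq\sI(t:u,c)\leq s+e.
\end{equation}
Hence $\cJ\leq\kappa h+(e-s)/8$. In particular $M\leq(\kappa+1)\log n$.

Now compare the given triple with $(A+t,B+t,-t)$. We have $\sS(-t;u)=s$, and \eqref{tz} gives $\sH(z+t)\leq\sH(z)+s+e$. By \eqref{inter},
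\[\sI(A+t:B+t)\leq\sI(A+t:t)+\sI(A:B\,|\,t)\leq\sI(t:u,c)+\sI(A:B)+\sI(t:w)=\sI(A:B)+s+e.\]
It follows that $\kappa e-\frac98(s+e)\leq\delta$, which implies \eqref{e0} because $\kappa\geq4$. In particular $e\leq\delta+s$. So $\cJ\leq\kappa h+\delta$, and this is \eqref{Mh}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{entropy}]
Assume that $M>405\kappa$. We shall bound $d$ in terms of $\kappa$. The constants implied by $O(\cdot)$ are absolute: they do not depend on $\kappa$, $d$, $m$ or $n$.

\smallskip
\noindent\emph{Step 1. Five ordered cuts.}
Choose a triple with deficit at most $1$, and let $E$ be an event of positive probability, possibly on an enlarged probability space. Conditioning on the indicator of $E$ changes $\cJ$ by at most $(\kappa+2)\log2$. Deficits are non-negative, so the deficit $\delta_E$ of the triple conditioned on $E$ satisfies
\begin{equation}\label{event}
\bP(E)\,\delta_E\leq1+(\kappa+2)\log2\leq2\kappa.
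\end{equation}

Let $p(\cdot\,|\,w)$ be the conditional law of the cut, and let $E_0=\{p(c\,|\,w)>1/100\}$. Conditioned on $E_0$ we have $\sH(c\,|\,w)\leq\log100<5$. If $\bP(E_0)\geq1/100$, then \eqref{Mh} and \eqref{event} give $M\leq405\kappa$. So $\bP(E_0)<1/100$, and therefore $\bE\,p(c\,|\,w)\leq1/50$.

Given $w$, sample five cuts $\bc=(c_1,\ldots,c_5)$ from $p(\cdot\,|\,w)$, independently of each other and of $t$. Any two of them coincide with probability at most $1/50$. They are thus all distinct with probability at least $4/5$. By symmetry the event $E=\{c_1<\dots<c_5\}$ has probability at least $1/150$.

\emph{From now on all laws are conditioned on $E$.} We put
\[u=w+t,\qquad s=\sS(t;w),\qquad\eta=\kappa+s/\kappa.\]
The variables $\bc$ and $t$ are still conditionally independent given $w$. By \eqref{event}, each of the five triples obtained by cutting $w$ at some $c_i$ has deficit $O(\kappa)$. The quantities $\sI(c_i:c_1,\ldots,c_{i-1}\,|\,w)$ vanished before the conditioning, so each is now at most $150\log2$. Adding them up,
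\begin{equation}\label{indep}
\sum_i\sH(c_i\,|\,w)-\sH(\bc\,|\,w)=O(1).
\end{equation}
In particular, conditioning on other cuts lowers $\sH(c_i\,|\,w)$ by $O(1)$ only. By \eqref{indep} and \eqref{e0},
\begin{equation}\label{equiv}
\sI(\bc:t\,|\,u)=\sH(\bc\,|\,u)-\sH(\bc\,|\,w)\leq\sum_i\sI(c_i:t\,|\,u)+O(1)=O(\eta).
\end{equation}
Consequently
\begin{equation}\label{sharp}
s^\sharp:=\sS(t;(w,\bc))=s+\sI(\bc:t\,|\,u)=s+O(\eta).
\end{equation}

\smallskip
\noindent\emph{Step 2. Deleting an end of the word.}
Fix $i<j$ and split $w=XYZ$ at $c_i$ and $c_j$. Put
\[a=\sI(|X|:Z\,|\,XY),\qquad b=\sI(|Z|:X\,|\,YZ).\]
We compare the triple $(X,Y,t)$ with $(X,YZ,t)$. They have the same $t$ and the same $z$. Moreover
\begin{gather*}
\sH(c_i\,|\,XY)=a+\sH(c_i\,|\,w,c_j)\geq a+\sH(c_i\,|\,w)-O(1),\\
\sI(X:Y)\leq\sI(X:Y,Z)=\sI(X:YZ)+b.
\end{gather*}
The deficit of $(X,YZ,t)$ is $O(\kappa)$, so
\[\kappa a-b+\tfrac14\bigl(s-\sS(t;XY)\bigr)\leq O(\kappa).\]
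The same comparison of $(Y,Z,t)$ with $(XY,Z,t)$ gives
\[\kappa b-a+\tfrac14\bigl(s-\sS(t;YZ)\bigr)\leq O(\kappa).\]
Adding these inequalities and using \eqref{sharp} we obtain
\[(\kappa-1)(a+b)+\tfrac14\bigl(s^\sharp-\sS(t;XY)\bigr)+\tfrac14\bigl(s^\sharp-\sS(t;YZ)\bigr)\leq O(\eta).\]
All three terms are non-negative, the last two by data processing. Hence each is $O(\eta)$.

Let $L$ be the part of $w$ before $c_2$ and $R$ the part after $c_4$. From now on $(A,B)$ denotes $w$ cut at $c_3$. Taking $(i,j)=(1,2)$ and $(4,5)$ we get
\begin{equation}\label{ends}
\sS(t;L)\geq s^\sharp-O(\eta),\qquad\sS(t;R)\geq s^\sharp-O(\eta).
\end{equation}
Taking $(i,j)=(2,3)$ and $(3,4)$ we get
\begin{equation}\label{visible}
\sI(|L|:B\,|\,A)=O(\eta),\qquad\sI(|R|:A\,|\,B)=O(\eta).
\end{equation}

\smallskip
\noindent\emph{Step 3. A variable shared by both halves.}
Put $V=(w,c_2,c_4)$, so that $V+t=(u,c_2,c_4)$. Let $t'$ be a copy of $t$ given $V+t$, conditionally independent of all the previous variables. Put $Q=(t,t')$ and $q=\sI(Q:V)$. We have
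\[\sI(t':V\,|\,t)=\sI(t':V+t,t)-\sI(t':t)=\sI(t:V+t)-\sI(t:t').\]
Therefore
\[q=\sS(t;V)-\sI(t:t')\leq s^\sharp-\sI(t:t').\]
The word $L+t$ is a function of $V+t$, so $\sI(t':L+t)=\sI(t:L+t)$. Using \eqref{ends} we get
\[\sI(Q:L)=\sI(t:L)+\sI(t':L+t,t)-\sI(t':t)\geq\sS(t;L)-\sI(t:t')\geq q-O(\eta).\]
In the same way $\sI(Q:R)\geq q-O(\eta)$.

To pass from $L$ to $A$, note first that by \eqref{equiv}
\[\sI(Q:\bc\,|\,w)=\sI(t':\bc\,|\,u,t)\leq\sI(t':\bc,t\,|\,u)=\sI(t':c_2,c_4\,|\,u)=\sI(t:c_2,c_4\,|\,u)=O(\eta).\]
Since $L$ is a function of $(A,c_2)$, this and \eqref{visible} give
\[\sI(Q:L)-\sI(Q:A)\leq\sI(Q:c_2\,|\,A)\leq\sI(B:c_2\,|\,A)+\sI(Q:c_2\,|\,w,c_3)=O(\eta).\]
The same argument, with $|R|$ in place of $c_2$, applies to $R$ and $B$. Finally, $Q$ and $c_3$ are conditionally independent given $V$. We conclude that
\begin{equation}\label{shared}
\sI(Q:A)\geq q-O(\eta),\qquad\sI(Q:B)\geq q-O(\eta),\qquad\sI(Q:A,B)\leq\sI(Q:V,c_3)=q.
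\end{equation}

\smallskip
\noindent\emph{Step 4. An upper bound for $q$.}
Let $t^*$ be a copy of $t$ given $w$, conditionally independent of all the previous variables. The triple $(A,B,t^*)$ has deficit $O(\kappa)$. We condition it on $Q$ and estimate each term of $\cJ$. By \eqref{indep},
\[\sH(c_3\,|\,w,Q)\geq\sH(c_3\,|\,V,Q)=\sH(c_3\,|\,V)\geq\sH(c_3\,|\,w)-O(1).\]
By \eqref{inter} and \eqref{shared},
\[\sI(A:B\,|\,Q)\leq\sI(A:B)-q+O(\eta).\]
We have $\sI(t^*:w\,|\,Q)\leq\sI(t^*:w,Q)=\sI(t^*:w)$ and $\sH(z\,|\,Q)\leq\sH(z)$. Since $\sI(Q:t^*,w)=\sI(Q:w)\leq q$, we also have
\[\sI(t^*:w+t^*\,|\,Q)\leq\sI(t^*:w+t^*)+q,\qquad\sH(t^*\,|\,Q)\geq\sH(t^*)-q.\]
Thus the average of $\cJ$ over the conditioned triples exceeds $\cJ(A,B,t^*)$ by at least $(1-\frac14-\frac18)q-O(\eta)$. This average is at most $M$, so
\begin{equation}\label{qsmall}
q=O(\eta).
\end{equation}

\smallskip
\noindent\emph{Step 5. A lower bound for $q$.}
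We compare $(A,B,t)$ with $(A,B,t-t')$. Clearly $\sI(t-t':w)\leq q$. The law of $(u,t,t')$ is symmetric in $t$ and $t'$, and the exchange takes $w=u-t$ to $u-t'=w+t-t'$. Hence $\sS(t-t';w)\leq2q$.

Given $V+t$, the vectors $t$ and $t'$ are independent and identically distributed. So \eqref{epi} gives
\[\sH(t-t')\geq\sH(t-t'\,|\,V+t)\geq\sH(t\,|\,V+t)+\tfrac d2\log2\geq\sH(t)-s^\sharp+\tfrac d2\log2.\]
The deficit of $(A,B,t)$ is $O(\kappa)$, therefore
\[\tfrac14(s-2q)+\tfrac18\bigl(\tfrac d2\log2-s^\sharp\bigr)\leq O(\kappa).\]
Together with \eqref{sharp} and \eqref{qsmall}, this yields an absolute constant $C_1$ such that
\[s+\tfrac d2\log2\leq C_1(\kappa+s/\kappa).\]
This is impossible if $\kappa\geq C_1$ and $d\geq3C_1\kappa$. For such $\kappa$ and $d$ we thus have $M\leq405\kappa$ for every $n$. The theorem follows with $C_0=\max(4,3C_1)$.
\end{proof}

For the rest of the paper we fix $d=\lceil C_0^2\rceil$. We shall use the theorem in the following dual form.

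\begin{cor}\label{dual}
Let $\xi$ and $\xi^*$ be non-negative functions on words such that $\xi(w)\leq\xi^*(w+t)$ for almost all non-empty $w$ and $t\in[-1,1]^d$. Let $(A,B)$ be a tame pair of words such that $B$ is non-empty and $z\in[-1,1]^d$. Then
\[\bE\log\xi(AB)+\tfrac12\sH(A,B)-\tfrac16\sI(A:B)\leq\log\|\xi^*\|_2+203.\]
\end{cor}
\begin{proof}
Let $t$ be uniform on $[-1,1]^d$ and independent of $(A,B)$. Then $\sH(t)\geq\sH(z)$ and $\sS(t;w)=\sH(w+t)-\sH(w)$. Theorem \ref{entropy} with $\kappa=C_0$ gives $\sH(c\,|\,w)\leq\frac13\sI(A:B)+\sS(t;w)+405$. Hence
\[\sH(A,B)=\sH(w)+\sH(c\,|\,w)\leq\sH(w+t)+\tfrac13\sI(A:B)+405.\]
It remains to use $\xi(w)\leq\xi^*(w+t)$ and to apply \eqref{gibbs} to $\xi^*$ and $w+t$.
\end{proof}

\section{The free group factor as a quantum homogeneous space}\label{secfree}
We first specify the groups to which our result applies.

\begin{dfn}\label{large}
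Let $G$ be a connected semisimple Lie group with finite centre, and let $U$ be the nilpotent factor of its Iwasawa decomposition. We call $G$ \emph{large} if the Lie algebra $\mathfrak u$ of $U$ has an abelian subalgebra of dimension $d$.
\end{dfn}

\begin{rem}
The groups $\mathrm{SL}_n(\R)$ and $\mathrm{SO}_0(n,1)$ are large for $n>d$. So is every non-compact simple $G$ of sufficiently large dimension. Indeed, a maximal abelian ideal of $\mathfrak u$ is its own centralizer. If its dimension is $k$, then $r=\dim\mathfrak u\leq k+k^2$. The Levi factor of a minimal parabolic subalgebra acts faithfully on the sum of $\mathfrak u$ and its opposite, so $\dim G\leq2r+4r^2$. Up to local isomorphism, only finitely many non-compact simple groups are therefore excluded.
\end{rem}

\subsection{Free Bogoliubov actions}
Let $\pi$ be an orthogonal representation of $G$ on a non-zero separable real Hilbert space $\cH_\R$, with complexification $\cH$. Let $\cF=\bigoplus_{k\geq0}\cH^{\otimes k}$ be the full Fock space and $\ell(e)$ the left creation operators. We put
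\[N=\{\ell(e)+\ell(e)^*:e\in\cH_\R\}''.\]
By Voiculescu's theorem \cite{VDN}, the vacuum state $\tau$ is a faithful trace on $N$, we have $\Lp^2(N)=\cF$, and $N$ is the von Neumann algebra of the free group on $\dim\cH_\R$ generators. The unitaries $\bigoplus_k\pi(g)^{\otimes k}$, which we also denote by $\pi(g)$, implement the \emph{free Bogoliubov action} $\alpha$ of $G$ on $N$.

The $*$-algebra of polynomials in the generators is spanned by the Wick products
\begin{equation}\label{wick}
W(e_1\otimes\dots\otimes e_k)=\sum_{l=0}^k\ell(e_1)\cdots\ell(e_l)\,\ell(e_{l+1})^*\cdots\ell(e_k)^*,\qquad e_i\in\cH_\R.
\end{equation}
For an algebraic tensor $\xi$, the operator $W(\xi)$ maps the vacuum to $\xi$, and $\alpha_g(W(\xi))=W(\pi(g)\xi)$.

We assume that $\pi$ is \emph{tempered}, i.e. weakly contained in the regular representation. The next lemma replaces tensors by non-negative functions. Let $P$ be the minimal parabolic subgroup opposite to $U$, and let $\Omega=G/P$. This is a compact manifold, on which we fix a smooth measure. Let $\cW=\bigsqcup_{k\geq0}\Omega^k$ be the space of words with letters in $\Omega$, and let $\pi_0$ be the Koopman representation of $G$ on $\Lp^2(\cW)$. It preserves positivity. We write $\bar A$ for the word $A$ read backwards. For non-negative functions on $\cW$ we put
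\[T(\xi_1,\xi_2,\xi_3)=\int_{\cW^3}\xi_1(\bar A_1A_2)\,\xi_2(\bar A_2A_3)\,\xi_3(\bar A_3A_1)\,dA_1\,dA_2\,dA_3.\]

\begin{lem}\label{modulus}
There is a map $\xi\mapsto|\xi|$ from $\cF$ to the non-negative functions in $\Lp^2(\cW)$ such that $\||\xi|\|_2=\|\xi\|$ and $|\pi(g)\xi|=\pi_0(g)|\xi|$. For algebraic tensors it satisfies
\[\bigl|\tau\bigl(W(\xi_1)W(\xi_2)W(\xi_3)\bigr)\bigr|\leq T(|\xi_1|,|\xi_2|,|\xi_3|).\]
\end{lem}
\begin{proof}
We realize $\pi$ on the boundary, as is done for free groups in \cite{KS}. Since $\Omega$ is compact, $\Cs^*_r(G)$ is a subalgebra of $\Cs(\Omega)\rtimes_rG$. A representation of a $\Cs^*$-subalgebra extends to the whole algebra on a larger Hilbert space. So $\pi$ is contained in the unitary part of a covariant representation of $\Cs(\Omega)$. By Mackey's imprimitivity theorem, the latter acts on a space $\Lp^2(\Omega;\mathcal L)$ by the Koopman representation twisted by a unitary cocycle.

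Regard $\mathcal L$ as a real Hilbert space. We obtain an equivariant real isometry $\cH_\R\rightarrow\Lp^2(\Omega;\mathcal L)$. A vector $\xi\in\cF$ becomes a function on $\cW$, whose value at $w\in\Omega^k$ lies in the complexification of $\mathcal L^{\otimes k}$. Put $|\xi|(w)=\|\xi(w)\|$. The first two properties are clear.

By \eqref{wick}, the trace of a product of three Wick products is computed as follows. One splits each tensor into two parts and contracts the second part of $\xi_i$ with the reversed first part of $\xi_{i+1}$, with indices modulo $3$. The result is the integral over $\cW^3$ of
\[\mathrm{Tr}\bigl(\xi_1(\bar A_1A_2)\,\xi_2(\bar A_2A_3)\,\xi_3(\bar A_3A_1)\bigr),\]
where each factor is regarded as a Hilbert--Schmidt operator between tensor powers of the complexified $\mathcal L$. The modulus of this trace is at most the product of the three Hilbert--Schmidt norms.
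\end{proof}

\subsection{A trilinear estimate}
Fix a basis of right invariant vector fields on $G$. For $f\in\Cs_c^\infty(G)$ let $\|f\|_{(d)}$ be the sum of the $\Lp^1$-norms of all derivatives of $f$ of order at most $d$ along these fields. From now on $C$ denotes constants that depend only on $G$ and on the fixed choices.

\begin{prp}\label{tri}
Let $G$ be large. If $f\in\Cs_c^\infty(G)$ and $\xi_0\in\Lp^2(\cW)$ are non-negative and $\xi=\pi_0(f)\xi_0$, then
\[T(\xi,\xi,\xi)\leq C\|f\|_{(d)}^3\|\xi_0\|_2^3.\]
\end{prp}
\begin{proof}
Let $Z\cong\R^d$ be the subgroup of $U$ given by Definition \ref{large}. The orbit map identifies $U$ with an open subset of $\Omega$ of full measure. Malcev coordinates identify $U$ with $\R^d\times\R^m$ in such a way that $Z$ acts by translating the position. By compactness, finitely many $G$-translates of the open set $(-1,1)^d\times\R^m$ cover $\Omega$. We thus obtain finitely many charts $\R^d\times\R^m\rightarrow\Omega$ with open images of full measure, and a Borel partition $\Omega=\bigsqcup_j\Omega_j$, such that:
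\begin{itemize}
\item in the $j$-th chart a conjugate $Z_j$ of $Z$ acts by translating the position;
\item the points of $\Omega_j$ lie in the $j$-th chart and have position in $[-1,1]^d$.
\end{itemize}

Consider the $j$-th chart, and use its Lebesgue measure in place of the smooth measure on $\Omega$. Vectors of $\Lp^2(\cW)$ are then multiplied by the square root of the Radon--Nikodym derivative, and $\pi_0|_{Z_j}$ becomes the translation of words. The derivatives of $\xi$ along these translations satisfy $\|\partial^\beta\xi\|_2\leq C\|f\|_{(d)}\|\xi_0\|_2$ for $|\beta|\leq d$. Put
\[\xi_j^*(w)^2=C\sum_{|\beta|\leq d}\int_{[-2,2]^d}|\partial^\beta\xi(w+r)|^2\,dr.\]
The Sobolev inequality on a cube, applied along almost every orbit, shows that for a suitable $C$
\begin{equation}\label{major}
\xi(w)\leq\xi_j^*(w+t)\quad\text{for almost all $w$ and all }t\in[-1,1]^d.
\end{equation}
By Fubini's theorem, $\|\xi_j^*\|_2\leq C\|f\|_{(d)}\|\xi_0\|_2$.

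Split $\cW^3$ into finitely many parts, by prescribing for each $i$ either that $A_i$ is empty or which set $\Omega_j$ contains its first letter. Fix one part. By monotone convergence it suffices to bound the integral $T_S$ over a subset $S$ of this part with the following properties. The lengths are bounded on $S$, all letters lie in a compact subset of the intersection of the charts, and the three factors of the integrand are bounded and bounded away from zero.

Assume that $T_S>0$. Let $(A_1,A_2,A_3)$ be the random element of $S$ whose density is the integrand divided by $T_S$. It is tame in every chart, and
\[\log T_S=\sum_{i=1}^3\bE\log\xi(\bar A_iA_{i+1})+\sH(A_1,A_2,A_3).\]
Submodularity of entropy gives $\sH(A_1,A_2)+\sH(A_3,A_1)\geq\sH(A_1,A_2,A_3)+\sH(A_1)$. Therefore
\[\sum_i\sH(A_i,A_{i+1})-2\sH(A_1,A_2,A_3)\geq\sI(A_1:A_2,A_3)\geq\sI(A_1:A_2).\]
Averaging this inequality over the cyclic permutations we get
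\begin{equation}\label{three}
\log T_S\leq\sum_{i=1}^3\Bigl(\bE\log\xi(\bar A_iA_{i+1})+\tfrac12\sH(A_i,A_{i+1})-\tfrac16\sI(A_i:A_{i+1})\Bigr).
\end{equation}

If $A_{i+1}$ is empty on $S$, then the $i$-th summand is at most $\log\|\xi\|_2$ by \eqref{gibbs}. Otherwise the first letter of $A_{i+1}$ lies in a fixed $\Omega_j$. The summand may be computed in the $j$-th chart, since the Radon--Nikodym derivative cancels between its first two terms and does not affect the third. Corollary \ref{dual} and \eqref{major}, applied to the pair $(\bar A_i,A_{i+1})$, bound it by $\log\|\xi_j^*\|_2+203$. In both cases the summand in \eqref{three} is at most $\log(C\|f\|_{(d)}\|\xi_0\|_2)$.
\end{proof}

\subsection{The main theorem}
\begin{thm}\label{main}
Let $G$ be a large semisimple Lie group and let $\pi$ be a non-zero tempered orthogonal representation of $G$ on a separable Hilbert space. Then $N\cong\Lp(\mathbb F_\infty)$, the free Bogoliubov action $\alpha$ is ergodic, and for every $f\in\Cs_c(G)$ there is a constant $C_f$ such that
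\[\|\alpha_f(x)\|\leq C_f\|x\|_1,\qquad x\in N.\]
Consequently $\Lp(\mathbb F_\infty)$ is a compact quantum homogeneous space of $G$.
\end{thm}
\begin{proof}
The representation on $\cF\ominus\mathbb C=\cH\otimes\cF$ is tempered and $G$ is not amenable, so it has no invariant vectors. Hence $\alpha$ is ergodic. Moreover $\dim\cH=\infty$, since otherwise $\cH\otimes\cH$ would contain an invariant vector. So $N\cong\Lp(\mathbb F_\infty)$.

Let $f\in\Cs_c^\infty(G)$ be non-negative and let $x=W(\zeta)$ be a polynomial. Put $\xi=\pi_0(f)|\zeta|$. By Lemma \ref{modulus} and Proposition \ref{tri},
\begin{align*}
|\tau(\alpha_f(x)^3)|&\leq\int_{G^3}f(g_1)f(g_2)f(g_3)\,\bigl|\tau\bigl(\alpha_{g_1}(x)\alpha_{g_2}(x)\alpha_{g_3}(x)\bigr)\bigr|\,dg_1\,dg_2\,dg_3\\
&\leq T(\xi,\xi,\xi)\leq C\|f\|_{(d)}^3\|x\|_2^3.
\end{align*}
By Kaplansky's density theorem the resulting inequality holds for all $x\in N$. For $x\geq0$ its left-hand side is $\|\alpha_f(x)\|_3^3$. Writing a general element as a combination of four positive ones, we obtain
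\begin{equation}\label{23}
\|\alpha_f(x)\|_3\leq C\|f\|_{(d)}\|x\|_2,\qquad x\in N.
\end{equation}

We now iterate. Fix a left invariant Riemannian metric on $G$. For $k\geq0$ choose a smooth probability density $f_k$, supported within distance $2^{-k}$ of the unit, with $\|f_k\|_{(d)}\leq C2^{dk}$. Put $p_k=2(3/2)^k$. The map $\alpha_{f_k}$ is a contraction of $N$. So \eqref{23} and the Riesz--Thorin theorem for non-commutative $\Lp^p$-spaces give
\[\|\alpha_{f_k}(x)\|_{p_{k+1}}\leq(C2^{dk})^{(2/3)^k}\|x\|_{p_k}.\]
The product of these constants converges. Hence $\mu_k=f_k*\dots*f_1*f_0$ satisfies $\|\alpha_{\mu_k}(x)\|_{p_{k+1}}\leq C\|x\|_2$, uniformly in $k$.

The probability measures $f_k*\dots*f_1$ are supported in a fixed compact set. Passing to a weakly convergent subsequence, we find that the corresponding $\mu_k$ converge in $\Lp^1(G)$ to a probability density $\mu\in\Cs_c(G)$. Then $\|\alpha_\mu(x)\|_p\leq C\|x\|_2$ for all finite $p$, and so
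\[\|\alpha_\mu(x)\|\leq C\|x\|_2.\]

Every non-negative $f\in\Cs_c(G)$ is dominated by a finite sum of left translates of $\mu$. By positivity, $\alpha_f$ is therefore bounded from $\|\cdot\|_2$ to the operator norm, and by linearity this holds for every $f\in\Cs_c(G)$. By duality each such $\alpha_f$ is also bounded from $\|\cdot\|_1$ to $\|\cdot\|_2$. So $\alpha_{\mu*\mu}$ is bounded from $\|\cdot\|_1$ to the operator norm. The domination argument, now with $\mu*\mu$, gives the same for every $f\in\Cs_c(G)$.

A bounded $*$-strongly convergent net converges in $\|\cdot\|_1$. Condition (ii) of Proposition \ref{crit} thus holds for $f\in\Cs_c(G)$, and by density for all $f\in\Lp^1(G)$. Hence $N$ is a compact QHS.
\end{proof}

\begin{cor}
In the situation of Theorem \ref{main} the following statements hold.
\begin{itemize}
\item[(i)] The unital $\Cs^*$-algebra $N_c$ is separable, simple and non-nuclear, and has a unique tracial state. Each of its non-zero unital covariant representations extends to a faithful normal representation of $\Lp(\mathbb F_\infty)$.
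\item[(ii)] Every $G$-smooth vector of $\Lp^2(N)$ belongs to $N$.
\item[(iii)] As $\pi$ varies, one obtains continuum many pairwise non-conjugate compact QHS of $G$.
\end{itemize}
\end{cor}
\begin{proof}
Statement (i) follows from Propositions \ref{crit} and \ref{cov}, together with the non-injectivity of $\Lp(\mathbb F_\infty)$.

By the Dixmier--Malliavin theorem \cite{DM}, a smooth vector is a finite sum of vectors $\pi(f)\zeta$ with $f\in\Cs_c^\infty(G)$ and $\zeta\in\cF$. These lie in $N$ by Theorem \ref{main}, which proves (ii).

The unitary principal series provides continuum many inequivalent irreducible tempered representations. Regard each of them as an orthogonal representation. It is then contained in the corresponding $\Lp^2(N)$. A representation on a separable space contains only countably many inequivalent irreducible ones, so each conjugacy class of actions arises at most countably many times. This proves (iii).
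\end{proof}

Statement (i) should be compared with the case of the trivial group. There Rosenberg's theorem \cite{Ro} shows that a separable $\Cs^*$-algebra with one quasi-equivalence class of representations is an algebra of compact operators.

\begin{rem}\label{small}
Inequality \eqref{ultra} fails for every free Bogoliubov action of a Lie group of dimension at most $6$, for instance $\mathrm{SL}_2(\R)$ or $\mathrm{SL}_2(\mathbb C)$. To see this, let $e\in\cH_\R$ be a smooth unit vector. Let $\omega$ be a weak$^*$ cluster point of the states given by the vectors $n^{-1/2}\sum_{k<n}e^{\otimes k}$. By \eqref{wick},
\[\omega(W(\xi))=(k+1)\langle\xi,e^{\otimes k}\rangle\]
for algebraic $\xi\in\cH^{\otimes k}$. Let $f\in\Cs_c(G)$ be a probability density supported near the unit, and put $\zeta_k=\int f(g)(\pi(g^{-1})e)^{\otimes k}\,dg$. Then $\omega(\alpha_f(W(\xi)))=(k+1)\langle\xi,\zeta_k\rangle$. So \eqref{ultra} would imply $\sum_k(k+1)^2\|\zeta_k\|^2<\infty$.

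On the other hand, $1-\langle\pi(g)e,e\rangle$ vanishes to second order at the unit. Hence $\|\zeta_k\|^2$ is bounded below by a positive multiple of $k^{-(\dim G)/2}$, and the series diverges when $\dim G\leq6$.
\end{rem}

\end{document}
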